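\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathfrak A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thrm}{Theorem}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thrm]{Definition}

\begin{document}
\title{Einstein causality for continuum limits of\\ Hamiltonian lattice gauge theory}
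\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Van Nuland and Stienstra (arXiv:2003.13492) constructed algebras for abelian lattice gauge theory that are stable under time evolution, as part of a programme whose goal is a local quantum gauge theory in the continuum. We prove the causality that this programme requires, for every compact connected gauge group and every space dimension $d\geq2$. We first show that the Kogut--Susskind Hamiltonian has a Lieb--Robinson velocity independent of the coupling $g$. We then show that on states with energy below the lattice cutoff, the speed of propagation is at most $1+o(1)$ times the speed of light as $g\to0$, in every direction, for all times and uniformly in the volume. Consequently, every weak-coupling continuum limit, including that along the asymptotically free trajectory of $\mathrm{SU}(3)$ in $3+1$ dimensions, satisfies Einstein locality and the local time-slice axiom. No mass gap, convergence of correlation functions or restoration of symmetry is assumed. We do not prove that these limits are nontrivial.
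\end{abstract}

\section{Introduction}

In a relativistic quantum field theory, observables in spacelike separated regions commute, and the observables in a double cone are determined by those near its base \cite{haag}. A Hamiltonian lattice model has neither property. Any construction of a field theory from such a model must therefore recover the light cone in the continuum limit.

In this paper we do so for the Hamiltonian lattice gauge theory of Kogut and Susskind \cite{KS} without matter fields. In units in which the speed of light is $1$, we establish the following properties:
\begin{enumerate}[label=C\arabic*:, ref=C\arabic*]
\item In all states, the speed of propagation is bounded independently of the coupling $g$.\label{C1}
\item In states whose energy above the vacuum is at most of the order of the inverse lattice spacing, this speed is at most $1+o(1)$ as $g\to0$, for all times and all volumes.\label{C2}
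\item The continuum limits of the vacuum sector satisfy Einstein locality and the local time-slice axiom with respect to the Minkowski light cone.\label{C3}
\end{enumerate}

\paragraph{Lattice gauge theory}
The operator algebraic approach to lattice gauge theory \cite{ASS,GR,vNS,vN} seeks a continuum algebra that carries the Yang--Mills dynamics and gives rise to a local quantum field theory. Van Nuland and Stienstra \cite{vNS} found algebras for finite abelian lattices that are preserved by the time evolution of every continuous potential. Van Nuland \cite{vN} took the continuum limit of these systems, retaining the electric part of the dynamics. Grundling and Rudolph \cite{GR} constructed the full nonabelian dynamics on an infinite lattice of fixed spacing.

The quantum dynamics in \cite{GR,vNS} is controlled through the operator norm of the potential divided by $\hbar$. In gauge theory $g^2$ plays the part of $\hbar$, so such estimates bound the speed of propagation by a multiple of $g^{-2}$. This diverges as the lattice spacing $a$ tends to zero, since $g^2\propto a$ in two space dimensions, and asymptotic freedom prescribes $g^{-2}\propto\log(1/a)$ in three.

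The classical limit does not settle the matter. In three dimensions a unit of physical time is $e^{c/g^2}$ lattice units, far beyond the range of semiclassical approximations. A region of fixed physical size is also expected to contain many plaquettes on which the field is not small. Moreover, no lattice symmetry relates space to time, and the speed of light is renormalised already in perturbation theory \cite{karsch}.

\paragraph{Propagation bounds}
The general bound on propagation in lattice systems is due to Lieb and Robinson \cite{LR}; see \cite{NSY} for a version covering unbounded on-site terms. Velocities that stay finite in a classical limit are known for perturbed harmonic lattices \cite{NRSS} and for large spins \cite{WH}, and \ref{C1} is a result of this kind. Morinelli, Morsella, Stottmeister and Tanimoto \cite{MMST} use Lieb--Robinson bounds to obtain locality in scaling limits of free scalar fields. They point out that asymptotically optimal velocities are needed to reach the true light cone.

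State-dependent bounds have been studied for low-energy states in \cite{OYL} and for the lattice $\phi^4$ model in \cite{LS}. The closest discussion that we know of for gauge fields is \cite[section S9]{chiral}. It notes the growth of the plaquette term, and uses a bound on the energy flux to obtain approximate microcausality for particular models on a finite sequence of lattices. We know of no earlier proof of \ref{C2} or \ref{C3} for a nonabelian gauge group in $d\geq2$ space dimensions.

\paragraph{The light cone at low energy}
Let $\tau_t$ be the time evolution, and let $P_E$ project onto the energies at most $E$ above the ground state, both in lattice units. Our main result, Theorem \ref{thm:main}, says the following for any fixed $v>1$ and $E$, once $g$ is small enough. If $A$ is any bounded operator supported in a set $X$, and $r\geq\max\{v|t|,\log^2(1/g)\}$, then some operator $A'$ with $\|A'\|\leq\|A\|$, supported within Euclidean distance $r$ of $X$, satisfies
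\begin{equation}\label{eq:main}
\|P_E(\tau_t(A)-A')P_E\|\leq |X|\,e^{-r^{1/8}}\|A\|\,.
\end{equation}
There is no upper limit on $t$ or on the volume. In physical units the energy window is $[0,E/a]$, which exhausts all finite energies as $a\to0$.

The proof compares the true evolution with one that has impenetrable moving walls, built from the decomposition of Haah, Hastings, Kothari and Low \cite{HHKL}. The two generators differ by quasi-local terms that are small on low-energy states, though not in norm. The main new step is to replace each such term by a quasi-local operator that is small in norm and acts in \emph{exactly} the same way on low-energy states. This removes the need for any analysis of large fields over long times.

We stress what is not proved. The continuum limits in \ref{C3} exist by compactness, and we do not show that they are nontrivial. We also prove no lower bound on the speed of propagation, and hence neither Lorentz covariance nor the relativistic spectrum condition.

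\medskip\noindent
Section \ref{sec:def} defines the model and proves \ref{C1}. Section \ref{sec:short} treats times of order $\log(1/g)$, and is where the speed $1$ appears. Section \ref{sec:lift} contains the replacement argument. Properties \ref{C2} and \ref{C3} are proved in sections \ref{sec:long} and \ref{sec:cont}.

\section{Definitions and basic results}\label{sec:def}

Fix $d\geq2$ and a compact connected Lie group $G\subseteq \mathrm O(N)$. We give real matrices the inner product $\tr(\xi^T\xi')$, with norm $|\cdot|$, and choose an orthonormal basis $(\theta_b)$ of the Lie algebra $\mathfrak g$.

Let $\Lambda=(\Z/L\Z)^d$, with $L\geq4$ even, carry the Euclidean distance of the torus. We write $X[r]:=\{y:\dist(y,X)\leq r\}$ and $x[r]:=\{x\}[r]$. The edge $e=(x,\mu)$ from $x$ to $x+\hat\mu$ carries a variable $U_e=U_\mu(x)\in G$. The plaquette $p=(x,\mu,\nu)$, with $\mu<\nu$, has holonomy
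\[
U_p:=U_\mu(x)U_\nu(x+\hat\mu)U_\mu(x+\hat\nu)^{-1}U_\nu(x)^{-1}.
\]
Both $e$ and $p$ are regarded as located at $x$. Accordingly the Hilbert space is $\cH=\bigotimes_{x\in\Lambda}L^2(G^d)$, and $\A(X)$ denotes the bounded operators acting on the factors in $X\subseteq\Lambda$. Let $\partial_{e,b}$ be the vector field generating $U_e\mapsto e^{s\theta_b}U_e$.

\begin{defi}
The \emph{Kogut--Susskind Hamiltonian} at coupling $g>0$ is
\[
H:=H_0+\sum_pw_p-E_0\,,\qquad H_0:=-\frac{g^2}2\sum_{e,b}\partial_{e,b}^2\,,\qquad w_p:=\frac{|U_p-1|^2}{2g^2}=\frac{\tr(1-U_p)}{g^2}\,,
\]
where $E_0$ is chosen so that the lowest eigenvalue of $H$ is $0$. We put $P_E:=1_{[0,E]}(H)$. For a set $S$ of plaquettes, we put $H^S:=H-\sum_{p\in S}w_p$ and $\tau^S_t(A):=e^{\ii tH^S}Ae^{-\ii tH^S}$, omitting $S$ when it is empty.
\end{defi}

\noindent
For $\mathrm{SU}(n)\subseteq\mathrm O(2n)$ this is the usual normalisation, in which the classical speed of light is $1$. Each $H^S$ is elliptic, so its unitary group preserves the smooth functions, and $\ran P_E$ is a finite-dimensional space of smooth functions. Gauge transformations commute with $H$ and preserve each $\A(X)$. Our estimates hold on all of $\cH$, and hence on the subspace where Gauss's law holds. Complex conjugation reverses time, so it will suffice to prove propagation bounds for $t\geq0$.

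Constants $C,c>0$ may depend on $d$, on $G\subseteq\mathrm O(N)$, and on parameters declared fixed. They never depend on $g$, $L$, $S$, times or subsets of $\Lambda$. The same applies to the threshold in the phrase `for small $g$'. We write $\ell:=\log(1/g)$.

Let $\E_X\colon B(\cH)\to\A(X)$ be the slice map given by the constant unit vector in the factors outside $X$. It is a $^*$-preserving projection of norm one. Put
\[
\delta_y(A):=\sup\{\|[A,B]\|:B\in\A(\{y\}),\ \|B\|\leq1\}\,.
\]

\begin{lem}\label{lem:slice}
For $A\in B(\cH)$ and $B\in\A(Y)$, we have
\[
\|A-\E_XA\|\leq2\sum_{y\notin X}\delta_y(A)\,,\qquad \|[A,B]\|\leq4\|B\|\sum_{y\in Y}\delta_y(A)\,.
\]
\end{lem}
\begin{proof}
When $X$ is the complement of one site, the first inequality is proved in \cite{NSW}. A general $\E_X$ is a product of such contractions. For the second inequality, take $X=\Lambda\setminus Y$.
\end{proof}

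\noindent We can now prove \ref{C1}. The coupling enters only in the prefactor.

\begin{thrm}\label{thm:LR}
For all $g>0$, all $S$, all disjoint $X,Y\subseteq\Lambda$ and all $A\in\A(X)$, $B\in\A(Y)$,
\[
\|[\tau_t^S(A),B]\|\leq Cg^{-2}|X|\,|t|\,e^{C|t|-\dist(X,Y)}\|A\|\|B\|\,.
\]
\end{thrm}
\begin{proof}
Let $t\geq0$ and $\|B\|=1$. Write $V:=\sum_{p\notin S}w_p$, and let $\tau^0$ be the evolution generated by $H_0$. Multiplication by the matrix $U_e$ is a unitary $u_e$ on $\mathbb C^N\otimes\cH$. Since $u_e\partial_{e,b}u_e^*=\partial_{e,b}-\theta_b$, we have
\[
u_eH_0u_e^*=H_0-J_e\,,\qquad J_e:=-g^2\sum_b\big(\theta_b\partial_{e,b}-\tfrac12\theta_b^2\big)\,.
\]
The symmetric operator $J_e$ preserves the finite-dimensional eigenspaces of $H_0$, so $\tau_s^0(u_e)=e^{\ii sJ_e}u_e$. In $F_e:=[V,J_e]=g^2\sum_b\theta_b\,(\partial_{e,b}V)$ the powers of $g$ cancel. Thus $F_e$ is a polynomial, independent of $g$, in the entries of those $U_{e'}$ for which $e'$ shares a plaquette with $e$. We denote this relation by $e'\sim e$. Duhamel's formula gives
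\begin{align*}
[V,\tau_s^0(u_e)]&=\ii\int_0^s\tau^0_r(u_e)\,u_e^*\,F_e\,\tau^0_{s-r}(u_e)\,dr\,,\\
\tau_t^S\tau_s^0(u_e)&=\tau^0_{t+s}(u_e)+\ii\int_0^t\tau_r^S\big([V,\tau^0_{t+s-r}(u_e)]\big)\,dr\,.
\end{align*}
Define $f_e(t):=\sup_{s\geq0}e^{-s}\|[\tau_t^S\tau_s^0(u_e),B]\|\leq2$. By the first identity, the Leibniz rule, and the equality $\|[u^*,B]\|=\|[u,B]\|$ for unitary $u$,
\[
\big\|\big[\tau^S_t([V,\tau^0_s(u_e)]),B\big]\big\|\leq Ce^s\max_{e'\sim e}f_{e'}(t)\,.
\]
If $e$ is not located in $Y$, then $\tau^0_{t+s}(u_e)$ commutes with $B$, and the second identity yields
\[
f_e(t)\leq C\int_0^te^{t-r}\max_{e'\sim e}f_{e'}(r)\,dr\,.
\]
We may iterate this $n=\lceil\dist(e,Y)/2\rceil$ times, and obtain
\[
f_e(t)\leq2e^t(Ct)^n/n!\leq2e^{C't-\dist(e,Y)}.
\]

Let $V_X$ be the sum of the terms of $V$ that involve an edge located in $X$. It follows that $\|[\tau^S_t(V_X),B]\|\leq Cg^{-2}|X|e^{Ct-\dist(X,Y)}$. The unitary $\Gamma_t:=e^{\ii tH^S}e^{-\ii t(H^S-V_X)}$ satisfies $\dot\Gamma_t=\ii\tau^S_t(V_X)\Gamma_t$ and $\tau_t^S(A)=\Gamma_t\tau^0_t(A)\Gamma_t^*$. Since $\tau_t^0(A)$ commutes with $B$,
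\[
\|[\tau^S_t(A),B]\|\leq2\|A\|\,\|\Gamma_t^*B\Gamma_t-B\|\leq2\|A\|\int_0^t\|[\tau^S_s(V_X),B]\|\,ds\,.\qedhere
\]
\end{proof}

\noindent
From now on $g\leq1/e$. By Lemma \ref{lem:slice} and Theorem \ref{thm:LR}, there is a constant $C_1$ such that
\begin{equation}\label{eq:loc}
\|\tau^S_t(A)-\E_{x[2r]}\tau_t^S(A)\|\leq|t|\,e^{-r/2}\|A\|\qquad\text{for }A\in\A(x[r]),\ r\geq C_1(\ell+|t|)\,.
\end{equation}
Let $\tail_x(A,r)$ be the norm distance from $A$ to $\A(x[r])$, so that $\|A-\E_{x[r]}A\|\leq2\tail_x(A,r)$. For small $g$ and any $A\in B(\cH)$, equation \eqref{eq:loc} implies
\begin{equation}\label{eq:tail}
\tail_x(\tau_t^S(A),2r)\leq\tail_x(A,r)+e^{-r/3}\|A\|\qquad\text{for }|t|\leq\ell,\ r\geq\ell^2\,.
\end{equation}

\section{Time evolution for short times}\label{sec:short}

In this section we show that, at low energy and for times up to $T\propto\ell$, a plaquette is hardly affected by changes of the Hamiltonian outside its light cone. We first bound the fields, then study a linearised evolution, and finally compare it with the true one.

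\subsection{Moments of the fields}

We call the self-adjoint operators
\[
z_{e,b}:=-\ii g\,\partial_{e,b}\,,\qquad z_{p,\alpha\alpha'}:=g^{-1}(U_p-1)_{\alpha\alpha'}
\]
the \emph{electric} and \emph{magnetic fields}. We label them by a single index $j$, with location $x_j\in\Lambda$, so that $H+E_0=\frac12\sum_jz_j^2$. Let $D=D(U)$ be the real matrix with entries $\partial_{e,b}(U_p)_{\alpha\alpha'}$, whose rows are magnetic indices and whose columns are electric ones. Let $\chi$ be the diagonal projection onto the plaquettes outside $S$.

By a \emph{coefficient} we mean a function of boundedly many edge variables that is bounded, together with each of its derivatives, independently of $g$, $L$ and $S$. Since $H_0$ commutes with the electric fields, we find on smooth functions that
\begin{equation}\label{eq:heis}
\ii[H^S,z_j]=\sum_kM^S_{jk}z_k+gf_j\,,\qquad M^S:=\begin{pmatrix}0&-D^T\chi\\ D&0\end{pmatrix}.
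\end{equation}
Here $M^S_{jk}$ and $f_j$ are coefficients, and $M^S_{jk}=0$ unless $\dist(x_j,x_k)\leq1$.

The commutator of a field with a coefficient is $g$ times a coefficient. Hence, if $z_J$ is a product of $|J|$ fields, then $[H^S,z_J]$ is a sum of at most $C_{|J|}$ terms $fz_{J'}$, with $f$ a coefficient and $|J'|\leq|J|$. Writing $|\phi|_n:=\max_{|J|\leq n}\|z_J\phi\|$, we obtain from Gronwall's inequality that
\begin{equation}\label{eq:gronwall}
|e^{-\ii tH^S}\phi|_n\leq e^{C_n|t|}|\phi|_n\,.
\end{equation}

\begin{lem}\label{lem:moments}
We have $z_j^2\leq C(H+1)$ for every $j$. For fixed $n$ and $E$, we have $|\psi|_n\leq C\|\psi\|$ for all $\psi\in\ran P_E$.
\end{lem}
\begin{proof}
A product of bump functions of width $g$ around $U_e=1$ shows that $E_0\leq C|\Lambda|$.

We begin with the magnetic fields. The Feynman--Kac formula expresses $\Tr e^{-\beta(H+E_0)}$ as an integral over independent Brownian loops in $G$, one for each edge, with weight $\exp(-\sum_p\int_0^\beta w_p)$. Let $\langle\cdot\rangle$ be the normalised expectation. The loop measure is invariant under inversion, and $w_p$ does not depend on the orientation or base point of $p$. Conditionally on the loops in two opposite coordinate hyperplanes through sites, the two halves of the torus are therefore independent, and their laws are mirror images. So $\langle\cdot\rangle$ is reflection positive.

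The chessboard estimate \cite{FILS} now gives $\langle F\rangle\leq\langle\prod_QF_Q\rangle^{1/|\Lambda|}$ for any bounded $F\geq0$ depending on the edges of a unit cube $Q_0$, where $F_Q$ is its reflected copy in the unit cube $Q$. Take $F=\exp(\int_0^\beta V_0)$ with $V_0:=2^{2-d}\sum_{p\subseteq Q_0}w_p$. Each plaquette lies in $2^{d-2}$ cubes, so the estimate reads
\[
\frac{\Tr e^{-\beta(H-V_0)}}{\Tr e^{-\beta H}}\leq\left(\frac{\Tr e^{-\beta H_0}}{\Tr e^{-\beta(H+E_0)}}\right)^{1/|\Lambda|}.
\]
Letting $\beta\to\infty$ gives $V_0\leq H+E_0/|\Lambda|\leq H+C$.

Next let $z=z_{e,b}$. The diamagnetic inequality $\|(z-y)\phi\|\geq\|z|\phi|\|$ shows that replacing $z^2$ by $(z-y)^2$ in $H$ leaves it nonnegative. In other words,
\[
\tfrac12z^2-\tfrac12(z-y)^2\leq H\qquad(y\in\R)\,.
\]
Multiply on both sides by $\pi^{-1/4}e^{-(z-y)^2/2}$ and integrate over $y$. This gives
\[
\tfrac12z^2-\tfrac14\leq\pi^{-1/2}\int_\R e^{-s^2}e^{\ii sz}He^{-\ii sz}\,ds\,.
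\]
Conjugation by $e^{\ii sz}$ fixes $H_0$ and replaces $U_e$ by $e^{sg\theta_b}U_e$ in the potential. The second derivative of the result in $s$ is bounded by $C$, and the term linear in $s$ integrates to zero. The right-hand side is thus at most $H+C$.

Finally, let $m_n:=\max_{|J|\leq n}\|z_JP_E\|$. For a unit vector $\psi\in\ran P_E$ and $|J|\leq n$,
\[
\|z_jz_J\psi\|^2\leq C\big\langle z_J\psi,\ z_J(H+1)\psi+[H,z_J]\psi\big\rangle\leq C(E+C_n)m_n^2\,.
\]
The second assertion follows by induction.
\end{proof}

\subsection{The linearised evolution}

For a fixed configuration $U$, consider the matrix $K^S(t):=e^{tM^S(U)}$. The entries in one row of $(M^S)^n$ comprise at most $C^n$ products of $n$ coefficients. The exponential series therefore gives
\begin{equation}\label{eq:crude}
\sum_k\Big(\|K^S_{jk}(t)\|_\infty+\sum_{e,b}\big(\|\partial_{e,b}K^S_{jk}(t)\|_\infty+\|\partial_{e,b}^2K^S_{jk}(t)\|_\infty\big)\Big)\leq Ce^{C|t|}\,.
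\end{equation}
Much more is true where the curvature is small. Given $T\geq1$, put $R:=C_2T$ for a constant $C_2$ chosen in the next proof, and let
\[
\cG_j:=\{U:|U_p-1|\leq g^{1/2}\text{ for all $p$ located in }x_j[R+3]\}\,.
\]

\begin{lem}\label{lem:linear}
Fix $v_1>1$. Let $g$ be small, $L>2R+10$ and $|t|\leq T$.
\begin{enumerate}[(1)]
\item We have $\sum_k\sup_{\cG_j}|K^S_{jk}(t)|\leq CT^{d+2}$.
\item If $S$ and $S'$ agree in $x_j[v_1T]$, then $\sum_k\sup_{\cG_j}|K^S_{jk}(t)-K^{S'}_{jk}(t)|\leq Ce^{-cT}$.
\end{enumerate}
\end{lem}
\begin{proof}
Set to zero the rows of $D$ located outside $x_j[R]$. This does not affect row $j$ of $(M^S)^n$ for $n\leq R$. It therefore changes the sums in the statement by at most $4\sum_{n>R}(CT)^n/n!$, which is at most $e^{-T}$ for a suitable $C_2$. We work with the truncated matrices. They involve only the $O(T^d)$ indices in $x_j[R+1]$, which we regard as a subset of $\Z^d$.

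Fix $U\in\cG_j$ and a unit vector $n\in\R^d$, and let $\varphi$ be the diagonal matrix with entries $n\cdot x_k$. We claim that
\begin{equation}\label{eq:speed}
\|[D,\varphi]\|\leq1+Cg^{1/2}\,.
\end{equation}
The covariant shifts $(\sT_\mu\zeta)(x):=U_\mu(x)\zeta(x+\hat\mu)U_\mu(x)^{-1}$ are orthogonal operators on $\mathfrak g$-valued functions. For a $\mathfrak g$-valued function $\xi=(\xi_\mu)$ on the edges located in $x_j[R+1]$, and a retained plaquette $p=(x,\mu,\nu)$, differentiation of $U_p$ gives
\begin{align*}
(D\xi)_p&=(\xi_\mu+\sT_\mu\xi_\nu)(x)\,U_p-U_p\,(\sT_\nu\xi_\mu+\xi_\nu)(x)\,,\\
([D,\varphi]\xi)_p&=n_\mu(\sT_\mu\xi_\nu)(x)\,U_p-n_\nu U_p\,(\sT_\nu\xi_\mu)(x)\,.
\end{align*}
Replacing $U_p$ by $1$ in the second line costs $Cg^{1/2}\|\xi\|$. The operators $\sT_\nu^*\sT_\mu$ and $\sT_\mu\sT_\nu^*$ differ by the holonomy of one plaquette, so they agree on the components of $\xi$ up to $Cg^{1/2}\|\xi\|$. Hence
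\begin{align*}
\sum_{\mu<\nu}\|n_\mu\sT_\mu\xi_\nu-n_\nu\sT_\nu\xi_\mu\|^2
&=\|\xi\|^2-\sum_{\mu,\nu}n_\mu n_\nu\langle\sT_\mu\xi_\nu,\sT_\nu\xi_\mu\rangle\\
&\leq(1+Cg^{1/2})\|\xi\|^2-\Big\|\sum_\mu n_\mu\sT_\mu^*\xi_\mu\Big\|^2,
\end{align*}
which proves \eqref{eq:speed}.

We now use exponential weights, following Combes and Thomas \cite{CT}. For $0<\beta\leq1$, let $\mathcal J$ be the diagonal matrix equal to $\beta^2$ on the plaquettes in $S$ and to $1$ on all other indices. Then, in operator norm,
\[
e^{\beta\varphi}\mathcal JM^S\mathcal J^{-1}e^{-\beta\varphi}=M_0+\beta[\varphi,M_0]+O(\beta^2)\,,\qquad M_0:=\begin{pmatrix}0&-D^T\chi\\ \chi D&0\end{pmatrix}.
\]
The matrix $M_0$ is skew-symmetric, and $\|[\varphi,M_0]\|\leq\|[D,\varphi]\|$. Choosing $n$ parallel to $x_k-x_{k'}$, we conclude that
\begin{equation}\label{eq:CT}
|K^S_{kk'}(t)|\leq\beta^{-2}\exp\big(-\beta|x_k-x_{k'}|+\beta(1+C\beta+Cg^{1/2})|t|\big)\,.
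\end{equation}
With $\beta=1/T$ this bounds every entry by $CT^2$, proving (1).

For (2), write
\[
K^S(t)-K^{S'}(t)=\int_0^tK^S(s)(M^S-M^{S'})K^{S'}(t-s)\,ds\,.
\]
The rows of $M^S-M^{S'}$ in $x_j[v_1T-1]$ vanish. Apply \eqref{eq:CT} to the first factor, with a fixed $\beta$ such that $1+C\beta+Cg^{1/2}\leq(1+v_1)/2$, and bound the entries of the last factor by $CT^2$. Every entry in row $j$ is then at most $CT^{d+3}e^{-\beta(v_1-1)T/2}$, and (2) follows.
\end{proof}

\subsection{Removing distant plaquettes}

\begin{prop}\label{prop:short}
Fix $v_1>1$ and $E>0$. There exist $\kappa,\sigma\in(0,1)$ such that the following holds for small $g$, with $T:=\kappa\ell$ and $L>2C_2T+10$. If $S$ and $S'$ agree within distance $v_1T$ of a plaquette $p$, then
\[
\big\|\big(\tau^S_{-t}\tau^{S'}_t(w_p)-w_p\big)P_E\big\|\leq g^\sigma\qquad(0\leq t\leq T)\,.
\]
\end{prop}
\begin{proof}
We approximate $\tau_t^S(z_jz_{j'})$ by
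\[
Q^S_{jj'}(t):=\sum_{k,k'}K^S_{jk}(t)K^S_{j'k'}(t)\,z_kz_{k'}\,.
\]
By \eqref{eq:heis}, the operator $\ii[H^S,z_kz_{k'}]$ equals $\sum_l(M^S_{kl}z_lz_{k'}+M^S_{k'l}z_kz_l)$ plus $g$ times boundedly many terms $fz_J$, with $f$ a coefficient and $|J|\leq1$. For a smooth function $F$ of $U$, we have
\[
\ii[H^S,F]=\sum_{e,b}\big(g(\partial_{e,b}F)z_{e,b}-\tfrac{\ii}2g^2(\partial_{e,b}^2F)\big)\,.
\]
Together with \eqref{eq:crude}, these facts give $\|(\ii[H^S,Q^S_{jj'}(s)]-\dot Q^S_{jj'}(s))\phi\|\leq Cge^{C|s|}|\phi|_3$ for smooth $\phi$. Integrating the derivative of $s\mapsto\tau^S_s(Q^S_{jj'}(t-s))\phi$ and using \eqref{eq:gronwall}, we get
\[
\|(\tau^S_t(z_jz_{j'})-Q^S_{jj'}(t))\phi\|\leq Cge^{CT}|\phi|_3\qquad(|t|\leq T)\,.
\]
The indicator function of the complement of $\cG_j$ is at most $g^{1/2}\sum_k|z_k|$, where $k$ runs over the magnetic indices in $x_j[R+3]$. Using \eqref{eq:crude} again, we obtain
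\begin{equation}\label{eq:frozen}
\big\|\big(\tau^S_t(z_jz_{j'})-1_{\cG_j\cap\cG_{j'}}Q^S_{jj'}(t)\big)\phi\big\|\leq Cg^{1/2}e^{CT}|\phi|_3\qquad(|t|\leq T)\,.
\end{equation}

Let $\psi\in\ran P_E$ be a unit vector, and put $\phi:=e^{\ii tH^S}\psi$. Lemma \ref{lem:moments} and \eqref{eq:gronwall} give $|\phi|_3\leq Ce^{CT}$. For second moments we need a better bound. It follows from \eqref{eq:frozen} applied to $\psi$, and Lemma \ref{lem:linear}(1):
\[
\|z_kz_{k'}\phi\|=\|\tau^S_{-t}(z_kz_{k'})\psi\|\leq CT^C+Cg^{1/2}e^{CT}\qquad\text{for all }k,k'.
\]
Now $w_p=\frac12\sum_jz_j^2$, summed over the $N^2$ indices of $p$. Apply \eqref{eq:frozen} to $\phi$ for both $S$ and $S'$, and bound the difference of $Q^S_{jj}(t)$ and $Q^{S'}_{jj}(t)$ on $\cG_j$ by both parts of Lemma \ref{lem:linear}. This yields
\[
\|(\tau^S_{-t}\tau^{S'}_t(w_p)-w_p)\psi\|=\|(\tau^{S'}_t(w_p)-\tau^S_t(w_p))\phi\|\leq CT^Ce^{-cT}+Cg^{1/2}e^{CT}.
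\]
Choose $\kappa<1$ with $C\kappa\leq1/4$, and then $\sigma<\min\{c\kappa,1/4\}$.
\end{proof}

\section{Operators that are small at low energy}\label{sec:lift}

If $A$ is self-adjoint and $AP_E$ is small, then $A-(1-P_E)A(1-P_E)$ is small in norm and agrees with $A$ on $\ran P_E$. However, it is not localised. We construct a quasi-local substitute, without assuming a spectral gap.

The idea is to complete $A^2$ to a local operator $\cN$ with real part $A^2$ that can raise the energy only slightly. Then powers of $\cN(\eta+\cN)^{-1}$ act almost as the identity where $A$ is large, and almost annihilate low-energy states. This imitates the use of conjugate functions to construct peak functions in $H^\infty$. Obtaining quasi-local operators from time averages with rapidly decaying kernels goes back to Hastings; see \cite{NSY}.

\begin{lem}\label{lem:step}
Fix $m\in\N\setminus\{0\}$ and $E_1>0$, put $k:=2m+6$, and let $g$ be small. Let $u\geq\ell/m$, $\eta:=e^{-u}$ and $0\leq E\leq E_1$. Suppose that $A\in\A(x[u^4])$ is self-adjoint, with
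\[
\|A\|\leq\eta^{-m}\,,\qquad\|AP_{E+(k+1)/u}\|\leq\eta\,.
\]
Then there is a self-adjoint $A'\in\A(x[2u^4])$ with
\[
\|A'\|\leq\|A\|\,,\qquad\|A-A'\|\leq2k\eta^{1/2}\,,\qquad\|A'P_E\|\leq\eta^2\,.
\]
\end{lem}
\begin{proof}
Note that $u$ is large when $g$ is small. Fix a smooth even probability density $\nu$ supported in $[-1,1]$ whose Fourier transform satisfies $|\hat\nu(t)|\leq Ce^{-|t|^{1/2}}$; a bump function of Gevrey order less than $2$ will do. For $\varepsilon>0$, define the bounded self-adjoint operator
\[
Y_\varepsilon:=\frac1\pi\int_{|t|>\varepsilon}\frac{\hat\nu(t/u)}t\,\tau_t(A^2)\,dt\,.
\]
Use \eqref{eq:loc} for $|t|\leq u^{7/2}$, where its factor $|t|$ cancels the singularity, and use the decay of $\hat\nu$ for larger $|t|$. Uniformly in $\varepsilon$, we find
\begin{equation}\label{eq:Yloc}
\|Y_\varepsilon-\E_{x[2u^4]}Y_\varepsilon\|\leq C\eta^{-2m}\big(u^{7/2}e^{-u^4/2}+e^{-u^{5/4}}\big)\leq\tfrac12\eta^{m+4}\,.
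\end{equation}

Write $P^{(i)}:=P_{E+i/u}$, and let $h(\xi):=2\int_{u\xi}^\infty\nu$. By Dirichlet's integral,
\[
1+\frac\ii\pi\int_{|t|>\varepsilon}\frac{\hat\nu(t/u)}te^{\ii t\xi}\,dt\longrightarrow h(\xi)\qquad(\varepsilon\to0)\,,
\]
pointwise and boundedly in $\xi$. Hence, if $H\psi=E'\psi$, then $(A^2+\ii Y_\varepsilon)\psi$ converges to
\[
\cN_0\psi:=h(H-E')A^2\psi\,.
\]
This defines $\cN_0$ on the finite-dimensional space $\ran P^{(k)}$, where the convergence is in norm. Since $h(\xi)=0$ for $\xi\geq1/u$, we have
\begin{equation}\label{eq:raise}
\cN_0P^{(i)}=P^{(i+1)}\cN_0P^{(i)}\qquad(0\leq i\leq k)\,.
\end{equation}
Only the values of $h$ on $[-E_1-1,\infty)$ enter the definition of $\cN_0$. We may therefore multiply $h$ by a fixed smooth cutoff, obtaining a compactly supported function $h_1(\xi)=\int f(t)e^{\ii t\xi}\,dt$ with $\|f\|_1\leq C(\|h_1\|_2+\|h_1'\|_2)\leq Cu$. Then $\cN_0P^{(k)}=\int f(t)P^{(k+1)}\tau_t(A^2)P^{(k)}\,dt$, so
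\begin{equation}\label{eq:N0}
\|\cN_0P^{(k)}\|\leq Cu\|AP^{(k+1)}\|^2\leq\eta^{3/2}\,.
\end{equation}
By \eqref{eq:Yloc}, we can choose $\varepsilon$ so small that
\begin{equation}\label{eq:N}
\cN:=A^2+\ii\,\E_{x[2u^4]}Y_\varepsilon\qquad\text{satisfies}\qquad\|(\cN-\cN_0)P^{(k)}\|\leq\eta^{m+4}\,.
\end{equation}
This $\varepsilon$ may depend on $L$ and $A$. That is harmless, because we shall not use any bound on $\|\cN\|$.

As $\cN$ has nonnegative real part, $\Pi:=\eta(\eta+\cN)^{-1}$ exists in $\A(x[2u^4])$. The identity
\[
\|(\eta+\cN)\phi\|^2=\eta^2\|\phi\|^2+2\eta\|A\phi\|^2+\|\cN\phi\|^2
\]
shows that $\|\Pi\|\leq1$, $\|1-\Pi\|\leq1$ and $\|A\Pi\|\leq\eta^{1/2}$. Put $\Theta:=(1-\Pi)^k$ and $A':=\Theta^*A\Theta$. Since $1-\Theta=\Pi\sum_{i<k}(1-\Pi)^i$, we have $\|A(1-\Theta)\|\leq k\eta^{1/2}$. This proves the first two estimates.

For the third, let $s_i:=\|(1-\Pi)^iP^{(k-i)}\|$. We have $(1-\Pi)^i=\eta^{-1}\Pi(1-\Pi)^{i-1}\cN$, so \eqref{eq:raise}, \eqref{eq:N0} and \eqref{eq:N} give
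\[
s_i\leq\eta^{1/2}s_{i-1}+\eta^{m+3}\qquad(1\leq i\leq k)\,.
\]
As $s_0\leq1$, it follows that $\|\Theta P_E\|=s_k\leq(k+1)\eta^{m+3}$. Hence $\|A'P_E\|\leq(k+1)\eta^3\leq\eta^2$.
\end{proof}

\begin{prop}\label{prop:lift}
Fix $E>0$ and $\sigma\in(0,1)$, and let $g$ be small. Suppose that $A$ is self-adjoint, with
\[
\|A\|\leq g^{-3}\,,\qquad\|AP_{E+1}\|\leq g^\sigma\,,\qquad\tail_x(A,r)\leq e^{-\sqrt r}\quad\text{for }r\geq\ell^3\,.
\]
Then there is a self-adjoint $\tilde A$ with
\[
\tilde AP_E=AP_E\,,\qquad\|\tilde A\|\leq Cg^{\sigma/4}\,,\qquad\tail_x(\tilde A,r)\leq Ce^{-r^{1/4}/4}\quad\text{for }r\geq0\,.
\]
\end{prop}
\begin{proof}
Put $m:=\lceil6/\sigma\rceil$, $k:=2m+6$ and $u_j:=2^{j-1}\sigma\ell$ for $j\geq0$. For small $g$ we have $u_0^4\geq\ell^3$ and $2(k+1)/u_0\leq1$. The operator $A_0:=\E_{x[u_0^4]}A$ satisfies $\|A-A_0\|\leq2e^{-u_0^2}$ and $\|A_0\|\leq e^{mu_0}$, and hence $\|A_0P_{E+1}\|\leq e^{-u_0}$.

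Repeated use of Lemma \ref{lem:step} gives self-adjoint $A_j\in\A(x[u_j^4])$ with
\[
\|A_j\|\leq\|A_0\|\,,\qquad\|A_jP_{E+2(k+1)/u_j}\|\leq e^{-u_j}\,,\qquad\|A_j-A_{j+1}\|\leq2ke^{-u_j/2}\,.
\]
They converge to an operator $A_\infty$ with $A_\infty P_E=0$ and $\|A_j-A_\infty\|\leq Ce^{-u_j/2}$. Then $\tilde A:=A-A_\infty$ satisfies $\tilde AP_E=AP_E$ and $\|\tilde A\|\leq Ce^{-u_0/2}=Cg^{\sigma/4}$. This norm bound also gives the tail bound for $r<u_0^4$. For $u_j^4\leq r<u_{j+1}^4$, we have $\tail_x(\tilde A,r)\leq e^{-\sqrt r}+Ce^{-u_j/2}$ and $u_j\geq r^{1/4}/2$.
\end{proof}

\section{Time evolution for arbitrary times}\label{sec:long}

Throughout this section we fix $v>v_1>1$ and $E>0$, and take $g$ small. We take $T=\kappa\ell$ and $\sigma$ from Proposition \ref{prop:short} for the energy $E+1$, and assume that $L>2C_2T+10$. For an automorphism $\alpha$ of $B(\cH)$, put
\[
\Delta_\alpha(x,y):=\sup\{\delta_y(\alpha(A)):A\in\A(\{x\}),\ \|A\|\leq1\}\leq2\,.
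\]

Given a nonempty $X\subseteq\Lambda$, we surround it by concentric walls at spacing $\lambda:=\ell^3$. In each time step the walls advance by $b:=v_1T+3$. At step $m\geq0$, the site $x$ lies in the shell with number
\[
n_m(x):=\big\lceil(\dist(x,X)-mb)/\lambda\big\rceil\,.
\]
For $m<m'$, define
\[
q_{m,m'}(x,y):=\max\big\{0,\ \dist(x,y)-(m'-m)\lambda,\ \lambda\big(n_{m'}(y)-n_m(x)\big)\big\}\,.
\]
The last entry measures how many walls a signal from $x$ at step $m$ must overtake to reach $y$ at step $m'$. The middle entry only serves to keep sums over sites under control. Clearly
\begin{equation}\label{eq:subadd}
q_{m,m'}(x,y)\leq q_{m,m''}(x,x')+q_{m'',m'}(x',y)\qquad(m<m''<m')\,.
\end{equation}

\subsection{A single time step}

\begin{prop}\label{prop:onestep}
For every $m\geq0$, $t'\in[0,T]$ and $\varepsilon>0$, there is a unitary $\tilde W_m$ with $\|(\tilde W_m-e^{-\ii t'H})P_E\|\leq\varepsilon$, such that $\alpha_m(A):=\tilde W_m^*A\tilde W_m$ satisfies
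\begin{equation}\label{eq:onestep}
\Delta_{\alpha_m}(x,y)\leq2\exp\big(-2q_{m,m+1}(x,y)^{1/7}\big)\qquad(x,y\in\Lambda)\,.
\end{equation}
\end{prop}
\begin{proof}
\emph{An evolution with impenetrable walls.}
Let $S_m$ consist of the plaquettes $(x,\mu,\nu)$ for which $n_m$ is not constant on $\{x,x+\hat\mu,x+\hat\nu\}$. For these, $\dist(x,X)$ is within $1$ of $mb+\lambda\Z$. Hence $S_m$ and $S_{m+1}$ are more than $v_1T$ apart. Put $S':=S_m\cup S_{m+1}$ and, as in \cite{HHKL},
\[
W(t):=e^{-\ii tH^{S_m}}\,e^{\ii tH^{S'}}\,e^{-\ii tH^{S_{m+1}}}\,.
\]
Then $W(t)^*AW(t)=\tau_t^{S_{m+1}}\tau_{-t}^{S'}\tau_t^{S_m}(A)$. The first two evolutions applied here preserve $\A(\{n_m\leq n\})$, and the third preserves the larger algebra $\A(\{n_{m+1}\leq n\})$. Let $\Delta_W$ refer to the automorphism $A\mapsto W(t')^*AW(t')$. Using \eqref{eq:tail} three times for the second line, we obtain
\begin{equation}\label{eq:DW}
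\begin{aligned}
\Delta_W(x,y)&=0&&\text{if }n_{m+1}(y)>n_m(x)\,,\\
\Delta_W(x,y)&\leq6e^{-\dist(x,y)/24}&&\text{if }\dist(x,y)>8\ell^2\,.
\end{aligned}
\end{equation}
On smooth vectors, differentiation gives
\[
\ii\dot W(t)=\Big(H+\sum_{p\in S_m}R_p(t)\Big)W(t)\,,\qquad R_p(t):=\tau^{S_m}_{-t}\tau^{S'}_t(w_p)-w_p\,.
\]

\emph{Correcting the evolution.}
By Proposition \ref{prop:short} and \eqref{eq:tail}, each $R_p(t)$ with $t\in[0,T]$ satisfies the hypotheses of Proposition \ref{prop:lift} at the location $x_p$ of $p$. Since $P_E$ has finite rank, $t\mapsto R_p(t)P_E$ is norm continuous. Apply Proposition \ref{prop:lift} on a fine grid of times and interpolate linearly. We obtain norm continuous self-adjoint $\tilde R_p(t)$ that obey the norm and tail bounds of that proposition, and for which
\[
\sum_{p\in S_m}\|(R_p(t)-\tilde R_p(t))P_E\|\leq\varepsilon/T\qquad(0\leq t\leq T)\,.
\]
Put $\Phi_p(t):=W(t)^*\tilde R_p(t)W(t)$. Let $Z$ solve $\dot Z=\ii\sum_p\Phi_pZ$ with $Z(0)=1$, and define $\tilde W_m:=W(t')Z(t')$. For $\psi\in\ran P_E$,
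\[
\frac d{dt}Z(t)^*W(t)^*e^{-\ii tH}\psi=\ii Z(t)^*W(t)^*\sum_{p\in S_m}(R_p(t)-\tilde R_p(t))\,e^{-\ii tH}\psi\,.
\]
Thus $\|(\tilde W_m-e^{-\ii t'H})P_E\|\leq\varepsilon$.

\emph{The correction transmits little.}
We have $\|\Phi_p(t)\|\leq Cg^{\sigma/4}$. We also have $\tail_{x_p}(\Phi_p(t),r)\leq Ce^{-r^{1/4}/8}$: for $r\geq8\ell^2$ by \eqref{eq:tail}, and for smaller $r$ by the norm bound. Take the geometric mean of the two bounds, and telescope with the maps $\E_{x_p[r]}$. This writes $\Phi_p(t)$ as a sum over $r=0,1,\ldots$ of strongly continuous self-adjoint terms in $\A(x_p[r])$, of norm at most $Cg^{\sigma/8}e^{-r^{1/4}/16}$. The norms of all terms whose ball contains two given sites $x$ and $y$ therefore sum to at most $JF(\dist(x,y))$, where
\[
J:=Cg^{\sigma/8}\,,\qquad F(r):=(1+r)^{-d-1}e^{-r^{1/5}}\,.
\]

The function $F$ satisfies $\sum_{x'}F(\dist(x,x'))F(\dist(x',y))\leq C_FF(\dist(x,y))$ with $C_F$ independent of $L$. Under these conditions, the Lieb--Robinson bound \cite[Theorem 3.1]{NSY} states that $A\mapsto Z(t')^*AZ(t')$ satisfies the first inequality in
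\begin{equation}\label{eq:DZ}
\Delta_Z(x,y)\leq\frac2{C_F}\big(e^{2C_FJT}-1\big)F(\dist(x,y))\leq g^{\sigma/9}F(\dist(x,y))\qquad(x\neq y)\,.
\end{equation}

\emph{Combining the two factors.}
For contractions $A\in\A(\{x\})$ and $B\in\A(\{y\})$, we have $\|[\alpha_m(A),B]\|=\|[A',B']\|$, where $A':=W(t')^*AW(t')$ and $B':=Z(t')BZ(t')^*$. Here $\delta_{x'}(A')\leq\Delta_W(x,x')$ and $\delta_{x'}(B')\leq\Delta_Z(x',y)$. Let $Y$ be the set of $x'$ for which $\Delta_Z(x',y)\leq\Delta_W(x,x')$. Since $\E_YA'$ commutes with $\E_{\Lambda\setminus Y}B'$, Lemma \ref{lem:slice} gives
\[
\Delta_{\alpha_m}(x,y)\leq4\sum_{x'}\min\{\Delta_W(x,x'),\Delta_Z(x',y)\}\,.
\]
Write $\rho:=\dist(x,y)$ and $q:=q_{m,m+1}(x,y)$, and note that $q\leq\rho+\lambda$. We may assume that $q>0$.

If $\rho\geq\lambda$, then each $x'$ is at distance at least $\rho/2$ from $x$ or from $y$. So \eqref{eq:DW} and \eqref{eq:DZ} give $\Delta_{\alpha_m}(x,y)\leq e^{-\rho^{1/6}}$, while $q\leq2\rho$.

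If $\rho<\lambda$, then $q>0$ forces $n_{m+1}(y)>n_m(x)$. The term $x'=y$ then vanishes, so $\Delta_{\alpha_m}(x,y)\leq Ce^{-\sigma\ell/9}$, while $q\leq2\ell^3$.

In both cases \eqref{eq:onestep} follows for small $g$.
\end{proof}

\subsection{Many time steps}

We compose the steps by repeatedly doubling the time. Arguments over many scales are familiar from the study of long-range interactions, for instance \cite{KuSa}.

\begin{lem}\label{lem:many}
If the automorphisms $\alpha_m$ satisfy \eqref{eq:onestep}, then $\alpha_{m,m'}:=\alpha_{m'-1}\circ\dots\circ\alpha_m$ satisfies
\[
\Delta_{\alpha_{m,m'}}(x,y)\leq2\exp\Big(-\big(q_{m,m'}(x,y)-(m'-m)s\big)_+^{1/7}\Big)\,,\qquad s:=C(\log\lambda)^7\,.
\]
\end{lem}
\begin{proof}
For a constant $C_3$ chosen below, put
\[
\gamma_j:=1+\frac1{j+1}\,,\qquad s_j:=\big(C_3(j+2)^3\log\lambda\big)^7\,,\qquad r_0:=0\,,\qquad r_{j+1}:=2r_j+s_j\,.
\]
Let $s:=\sum_j2^{-j}s_j$. Then $r_j\leq2^{j-1}s\leq2^j\lambda$ for small $g$. It suffices to prove by induction on $j$ that
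\begin{equation}\label{eq:induction}
\Delta_{\alpha_{m,m'}}(x,y)\leq2\exp\big(-\gamma_j(q_{m,m'}(x,y)-r_j)_+^{1/7}\big)\qquad(1\leq m'-m\leq2^j)\,.
\end{equation}
The case $j=0$ is \eqref{eq:onestep}. For the induction step we may assume that $2^j<m'-m\leq2^{j+1}$ and that $h:=q_{m,m'}(x,y)-2r_j\geq s_j$. Let $m'':=m+2^j$ and $\vartheta:=(\gamma_j-\gamma_{j+1})/3\geq(j+2)^{-2}/3$. In the rest of the proof, $C$ depends only on $d$.

Take contractions $A\in\A(\{x\})$ and $B\in\A(\{y\})$. We must bound the commutator of $A':=\alpha_{m,m''}(A)$ and $B':=\alpha_{m'',m'}^{-1}(B)$. For $i=0,1,\ldots$, the sets
\[
X_i:=\{x':q_{m,m''}(x,x')\leq r_j+i\}\,,\qquad Y_i:=\{x':q_{m'',m'}(x',y)\leq r_j+i\}
\]
have at most $C(2^j\lambda+i)^d$ elements. By Lemma \ref{lem:slice} and the induction hypothesis,
\[
\|A'-\E_{X_i}A'\|\leq4\sum_{i'\geq i}|X_{i'+1}|\,e^{-\gamma_j(i')^{1/7}}\leq(2^j\lambda)^Ce^{-(\gamma_j-\vartheta)i^{1/7}}\,.
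\]
Telescoping gives $A'=\sum_iA_i$ with $A_i\in\A(X_i)$ and $\|A_i\|\leq(2^j\lambda)^Ce^{-(\gamma_j-\vartheta)i^{1/7}}$. In the same way $B'=\sum_iB_i$ with $B_i\in\A(Y_i)$ and the same bounds.

By \eqref{eq:subadd}, the sets $X_i$ and $Y_{i'}$ are disjoint unless $i+i'\geq h$, in which case $i^{1/7}+(i')^{1/7}\geq h^{1/7}$. Therefore
\[
\|[A',B']\|\leq(2^j\lambda)^Ce^{-(\gamma_j-2\vartheta)h^{1/7}}\Big(\sum_ie^{-\vartheta i^{1/7}}\Big)^2\leq(2^j\lambda)^{C'}e^{-\vartheta h^{1/7}}e^{-\gamma_{j+1}h^{1/7}}\,.
\]
Since $\vartheta h^{1/7}\geq\frac13C_3(j+2)\log\lambda$, the product of the first two factors on the right is at most $1$ if $C_3\geq3C'$. This proves \eqref{eq:induction} for $j+1$.
\end{proof}

\noindent We arrive at our main result, which is \ref{C2}.

\begin{thrm}\label{thm:main}
For every $v>1$ and $E>0$ there is a $g_0>0$ such that the following holds for all $g\leq g_0$ and all even $L\geq4$. Let $X\subseteq\Lambda$, $t\in\R$ and $r\geq\max\{v|t|,\log^2(1/g)\}$. Then for every $A\in\A(X)$ there is an $A'\in\A(X[r])$ with $\|A'\|\leq\|A\|$ and
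\[
\|P_E(\tau_t(A)-A')P_E\|\leq|X|\,e^{-r^{1/8}}\|A\|\,.
\]
If $A$ is gauge invariant, then $A'$ can be chosen gauge invariant.
\end{thrm}
\begin{proof}
We may assume that $t>0$, $\|A\|=1$, $X\neq\emptyset$ and $X[r]\neq\Lambda$. The last condition implies $L\geq c\ell^2$, so the standing assumption on $L$ holds. Put $n:=\lceil t/T\rceil$, and apply Proposition \ref{prop:onestep} with $t':=t/n$ for $m=0,\ldots,n-1$. Since $e^{-\ii t'H}$ preserves $\ran P_E$, the product $\tilde W_0\cdots\tilde W_{n-1}$ agrees there with $e^{-\ii tH}$ up to $n\varepsilon$. With $\alpha:=\alpha_{0,n}$, we thus have
\[
\|P_E(\tau_t(A)-\alpha(A))P_E\|\leq2n\varepsilon\,.
\]
Let $A':=\E_{X[r]}\alpha(A)$. The two parts of Lemma \ref{lem:slice} give
\[
\|\alpha(A)-A'\|\leq8\sum_{x\in X}\sum_{y\notin X[r]}\Delta_\alpha(x,y)\,.
\]
For such $x$ and $y$ we have $n_0(x)=0$ and $\lambda n_n(y)\geq r-nb$. As $g\to0$, we have $s=o(T)$ and $T=o(r)$, so
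\[
n(b+s)\leq(t+T)(v_1+o(1))\leq(v_1/v+o(1))\,r\,.
\]
Also $n(\lambda+s)\leq r^3$. Hence
\[
q_{0,n}(x,y)-ns\geq\max\{cr,\ \dist(x,y)-r^3\}\,.
\]
By Lemma \ref{lem:many}, the sum over $y$ is at most $Cr^{3d}e^{-(cr)^{1/7}}$. Because $r\geq\ell^2$, this is at most $e^{-r^{1/8}}/16$ for small $g$. Choosing $\varepsilon\leq e^{-r^{1/8}}/(4n)$ proves the estimate. For the last assertion, average $A'$ over the gauge group.
\end{proof}

\section{The continuum limit}\label{sec:cont}

We now restore the lattice spacing. We define continuum limits in the manner of the scaling algebras of Buchholz and Verch \cite{BV}, which requires no choice of renormalised fields.

\begin{defi}
A \emph{scaling sequence} consists of spacings $a_n\to0$, couplings $g_n\to0$ and even sizes $L_n$ with $a_nL_n\to\infty$, such that $g_n^{-1}$ is bounded by a power of $a_n^{-1}$.

For $(t,x)\in\R^{1+d}$, let $\sU_n(t,x)$ be the product of $e^{\ii tH/a_n}$ and the lattice translation by $\lfloor x/a_n\rfloor$ in the $n$-th model. Let $K\subseteq\R^d$ be compact, let $A_n\in\A(a_n^{-1}K\cap\Z^d)$ be gauge invariant, and let $f\in C_c^\infty(\R^{1+d})$. The sequence
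\[
A_n(f):=\int f(t,x)\,\sU_n(t,x)A_n\sU_n(t,x)^*\,dt\,dx
\]
is a \emph{smeared observable}, with \emph{localisation region} $\supp f+(\{0\}\times K)$. It is \emph{bounded} if $\sup_n\|A_n\|<\infty$, and \emph{tempered} if $\|A_n\|$ is bounded by a power of $a_n^{-1}$.
\end{defi}

\noindent
Both $g_n^2\propto a_n$ and $g_n^{-2}\propto\log(1/a_n)$ give scaling sequences. A fixed bounded function of any local gauge invariant field is an admissible $A_n$, however the field is renormalised. So is a Wilson loop of bounded physical size, multiplied by a polynomially bounded factor.

The ground state of $H$ is unique and positive by the Perron--Frobenius theorem, and hence invariant under translations and gauge transformations. We denote it by $\Omega_n$. Fix a free ultrafilter on $\N$. The bounded smeared observables act on the ultraproduct of the lattice Hilbert spaces. Let $\cH_\infty$ be the cyclic subspace that they generate from $\Omega:=(\Omega_n)$. For open $O\subseteq\R^{1+d}$, let $\cM(O)$ be the von Neumann algebra on $\cH_\infty$ generated by those with localisation region in $O$. We call $(\cM,\cH_\infty,\Omega)$ a \emph{continuum limit}.

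In our final result, which is \ref{C3}, $O(a_n^\infty)$ means $O(a_n^k)$ for every $k$.

\begin{thrm}\label{thm:cont}
Consider any scaling sequence and any of its continuum limits.
\begin{enumerate}[(1)]
\item If two tempered smeared observables have spacelike separated localisation regions, then
\[
\big\|[A_n(f),B_n(h)]\,1_{[0,1/a_n]}(H/a_n)\big\|=O(a_n^\infty)\,.
\]
Exchanging two such neighbouring factors changes the ground state expectation of a product of tempered smeared observables by $O(a_n^\infty)$.
\item The net $\cM$ is covariant under a strongly continuous unitary representation of the translation group $\R^{1+d}$, which fixes $\Omega$ and has positive energy.
\item Einstein locality: if $O_1$ and $O_2$ are spacelike separated, then $\cM(O_1)$ and $\cM(O_2)$ commute.
\item The local time-slice axiom: if $O$ is the open double cone based on an open ball in a hyperplane of constant time, and $O'$ is any open neighbourhood of that ball in $\R^{1+d}$, then $\cM(O)\subseteq\cM(O')$.
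\end{enumerate}
\end{thrm}
\begin{proof}
We first show that smeared observables transfer little energy. If $Y=(1-P_{E'})YP_E$ with $E'>E$, and $[H,Y]$ is bounded, then $Y=\int_0^\infty e^{-sH}[H,Y]e^{sH}\,ds$. Hence $\|Y\|\leq\|[H,Y]\|/(E'-E)$. Since $[H,A_n(f)]=\ii a_nA_n(\partial_tf)$, iteration gives
\begin{equation}\label{eq:transfer}
\|(1-P_{E'})A_n(f)P_E\|=O(a_n^\infty)
\end{equation}
for tempered observables and fixed $E'>E$. In particular, any product of them maps $\Omega_n$ into $\ran P_1$ up to $O(a_n^\infty)$. Note that $P_1=1_{[0,1/a_n]}(H/a_n)$.

\smallskip\noindent\textbf{(1)}
By compactness there are $v>1$ and $\delta>0$ such that $|x-y|\geq v|t-t'|+\delta$ for all $(t,x)$ in the first localisation region and $(t',y)$ in the second. Let $\varepsilon>0$. After a partition of unity and a time translation, we may assume that $h$ is supported in $|t'|\leq\varepsilon$. By Theorem \ref{thm:LR} and Lemma \ref{lem:slice},
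\[
B_n(h)=B_n'+O(a_n^\infty)\,,
\]
where $B'_n$ is supported within physical distance $C\varepsilon$ of the spatial projection of the second region. Here $C$ does not depend on $\varepsilon$.

Apply Theorem \ref{thm:main} to the integrand of $A_n(f)$, with $E=3$ and $r=(v|t|+\varepsilon)/a_n$. This $r$ exceeds $\log^2(1/g_n)$ for large $n$. As $P_3$ has finite rank, the compressed integral can be approximated arbitrarily well by a finite sum. We obtain
\begin{equation}\label{eq:dod}
P_3A_n(f)P_3=P_3A'_nP_3+O(a_n^\infty)\,,\qquad\|A_n'\|\leq\|f\|_1\|A_n\|\,.
\end{equation}
Here $A'_n$ is supported in the union, over $(t,x)$ in the first region, of the balls of physical radius $v|t|+2\varepsilon$ about $x$.

For small $\varepsilon$, the supports of $A_n'$ and $B_n'$ are disjoint. Equation \eqref{eq:transfer} holds for $B_n(h)$ and its adjoint, and hence for $B_n'$ and its adjoint. Up to $O(a_n^\infty)$, we therefore have
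\[
P_2[A_n(f),B_n(h)]P_2=P_2(A_n'P_3B_n'-B_n'P_3A_n')P_2=P_2[A_n',B_n']P_2=0\,.
\]
Two more applications of \eqref{eq:transfer} give $(1-P_2)[A_n(f),B_n(h)]P_1=O(a_n^\infty)$. This proves the first assertion, and the second follows from the remark after \eqref{eq:transfer}.

\smallskip\noindent\textbf{(2)}
Conjugation by $\sU_n(t,x)$ translates the test function in $A_n(f)$ by $(t,a_n\lfloor x/a_n\rfloor)$, which tends to $(t,x)$. Moreover $\|A_n(f)\|\leq\|f\|_1\|A_n\|$, and translation is continuous in $L^1$. The ultraproducts of the $\sU_n(t,x)$ therefore restrict to a strongly continuous representation on $\cH_\infty$ that fixes $\Omega$ and acts covariantly.

If $\psi_n$ is a polynomial in bounded smeared observables applied to $\Omega_n$, then the functions $t\mapsto\langle\psi_n,e^{\ii tH/a_n}\psi_n\rangle$ are uniformly bounded and equicontinuous. They are Fourier transforms of positive measures on $[0,\infty)$, and hence so is their limit. Thus the energy is positive.

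\smallskip\noindent\textbf{(3)}
The vectors $(\psi_n)$ just described are dense in $\cH_\infty$ and satisfy $\|(1-P_1)\psi_n\|\to0$. So the claim follows from (1).

\smallskip\noindent\textbf{(4)}
By (2), we may assume that the ball lies at time $0$. Let $A_n(f)$ be a bounded smeared observable with localisation region in $O$. For $v$ close to $1$ and $\varepsilon$ small, the operators $A_n'$ in \eqref{eq:dod} are supported in a fixed compact subset of the ball. They are uniformly bounded, and can be chosen gauge invariant.

If $h\in C_c^\infty(\R^{1+d})$ is supported close enough to the origin, then $A_n'(h)$ defines an element of $\cM(O')$. Since $P_3$ commutes with $\sU_n$, equation \eqref{eq:dod} shows that $A_n'(h)$ and $A_n(f*h)$ have the same limiting matrix elements between the vectors $(\psi_n)$. They therefore define the same operator on $\cH_\infty$. As $h$ runs through an approximate identity, this operator converges in norm to the one defined by $A_n(f)$, which consequently lies in $\cM(O')$.
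\end{proof}

\end{document}
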